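\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{natbib}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{Disc}

\allowdisplaybreaks

\newcommand{\ALG}{\texttt{FracRES}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Resultants in (almost) linear time]{\ALG: Resultants and discriminants in (almost) linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be integer polynomials of degree at most $d$ whose coefficients have at most $L$ bits. Resultants and discriminants of such polynomials underlie root separation bounds, the Sturm method, and the elimination of variables. The resultant has only $O(d(L+\ln d))$ bits, but the classical algorithms spend $\Ot(d^2L)$ bit operations to compute it.

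We present a Las Vegas algorithm, \ALG, which computes the resultant of every such pair with an expected number of $\Ot(d^{1+\eps}L)$ bit operations, for any fixed $\eps>0$. This is almost the time needed to read the input. As a consequence, the cost of eliminating a variable from two bivariate integer polynomials drops from $\Ot(d^4L)$ to $\Ot(d^{3+\eps}L)$. The same method computes the resultant of arbitrary bivariate polynomials over a finite field in almost linear time, which was known under genericity assumptions.

The proof is an amortization argument. We run the three-term recurrence of the Euclidean algorithm on fractional parts of rational numbers. The denominators then shrink as the recurrence proceeds, and their product divides the resultant. High-order lifting and multivariate evaluation supply the required fractional parts at a cost which is almost proportional to their length.
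\end{abstract}

\maketitle

\section{Introduction}
In this paper, we prove that the resultant of two integer polynomials of degree at most $d$, with coefficients of at most $L$ bits, can be computed with an expected number of $\Ot(d^{1+\eps}L)$ bit operations for every fixed $\eps>0$ (Theorem \ref{thm:main}). Here, $\Ot$ hides logarithmic factors. The algorithm, which we call \ALG, is of Las Vegas type: it accepts every input, its answer is always correct, and the expectation is over its own coin tosses. The input may have $2dL$ bits, so the bound is optimal up to $d^\eps$ and logarithmic factors. The best earlier bound known to us, with or without randomization, is $\Ot(d^2L)$. We also obtain almost linear bounds when the coefficients are polynomials over $\ZZ$ in a fixed number of variables (Theorem \ref{thm:multi}), or univariate polynomials over a finite field (Theorem \ref{thm:finite}).

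\subsection{Resultants and the benchmark problem}
Integer polynomials of degree $d$ with $L$-bit coefficients are the benchmark input for exact root isolation. \citet{BK12} show that, on this input, the evaluation-based algorithm \texttt{SqFreeEVAL} builds a subdivision tree of size $O(d(L+\ln d))$, just as the Sturm and Descartes methods do. All three bounds rest on the Mahler-Davenport inequality \citep{Dav85}, which compares a product of distances between roots with a discriminant. For \texttt{SqFreeEVAL}, this is the discriminant of $ff'$.

Part of the case which Burr and Krahmer make for evaluation is that it avoids the heavier algebraic primitives of other exact methods. This raises the question of how expensive those primitives really are. The whole subresultant sequence of $f$ and $g$ is much longer than the input. Its last term, the resultant, has essentially the same length as the input, and it is the term which many applications need. It is the projection step in the analysis of plane curves, it gives the discriminant, and it gives the norm of an algebraic number. Our benchmark problem is to compute this integer exactly.

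\subsection{The \ALG\ algorithm}
Suppose for the moment that $f$ is monic and that $f$ and $g$ are coprime. Then $|\Res(f,g)|$ is the number of elements of the finite ring $\Lambda=\ZZ[X]/(f,g)$. The \ALG\ algorithm counts these elements. It chooses a random additive map $\psi$ from $\Lambda$ to $\QQ/\ZZ$ and builds the monic polynomials $h_0,h_1,\ldots$ which are orthogonal for the pairing $\psi(vv')$. The denominator $s_i$ of $\psi(h_i^2)$ is an invariant factor of $\Lambda$, and $\#\Lambda=s_0s_1\cdots s_{d-1}$. To keep the recurrence from breaking down at small primes, we actually work over an extension of $\ZZ$ of logarithmic degree.

Over $\QQ$, the recurrence for orthogonal polynomials is the continued fraction behind the algorithms of Euclid, Sturm, and \citet{Lan50}. It has $d$ steps, and each may involve numbers with about $dL$ bits. Modulo $1$, step $i$ involves only numbers modulo $s_{i-1}$, so all of the steps together involve $\Ot(dL)$ bits. The polynomials $h_i$ are still too long to write down. We keep two of them at a time, in a compressed form.

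\subsection{Previous complexity results}
In \citep{Col71}, the resultant is computed modulo many small primes. With the fast Euclidean algorithm \citep{Moe73,Sch80}, each of the $\Ot(dL)$ primes costs $\Ot(d)$ operations, for a total of $\Ot(d^2L)$; see \citep[Chapter 11]{GG13}. The fast subresultant algorithms in \citep{Rei97,LR01} give the same bound. In \citep{Ber22}, norms are computed in quasi-linear time in Abelian number fields of smooth degree. That paper also analyzes the standard methods for arbitrary number fields and finds all of them to be at least quadratic in the degree.

More is known when $\ZZ$ is replaced by a polynomial ring over a field, with $L$ the degree of the coefficients. In \citep{Vil18}, the resultant of two \emph{generic} polynomials is computed with $(d^{2-1/\omega}L)^{1+o(1)}$ field operations, where $\omega$ is the exponent of matrix multiplication. In \citep{HL21}, an almost linear bound is reached over finite fields for generic polynomials of given total degrees.

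The work closest to ours is \citep{Vil23}. There, a Monte Carlo algorithm computes the \emph{largest invariant factor} of the Sylvester matrix of two coprime polynomials in $\FF_q[X,Y]$ in almost linear time. This factor is the resultant for generic inputs, and the general case is left open. The gap between the two problems can be large even for simple inputs. For $f=X^d-2$, the ring $\ZZ[X]/(f,f')$ has $2^{d-1}d^d$ elements, but it is annihilated by $2d$. Our algorithm finds all of the invariant factors, certifies them, and handles the carries which arise over $\ZZ$.

\subsection{Algebraic amortization and short representatives}
Our amortization is the inequality $s_i^{i+1}\leq\#\Lambda$. As in Davenport's argument, one quantity may be as large as the bound for a whole product, but few can be large at once. For dense integer matrices, this trade-off between the number and the size of the invariant factors is used in \citep{EGV00}, and in \citep{BLS20} the factors are extracted in batches of doubling size. We borrow that schedule. The relation between invariant factors and the filtration by degree appears in \citep{Laz85}, and randomization is used against breakdowns of the Lanczos recurrence in \citep{EK97}.

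To profit from the amortization, we represent an element of $\Lambda$ by a \emph{short} polynomial, which has degree about $d$ and coefficients of about $L$ bits. Short representatives of large powers come from high-order lifting \citep{Sto05}, in the double-plus-one form of \citep{PS12}. We apply it to the B\'ezout matrix, because the inverse of that matrix is a Hankel matrix, and it remains one when its entries are rounded. To convert to and from short representatives, we use the multivariate evaluation algorithm of \citet{KU11} and its transpose. This follows the power projection method of \citet{Sho94}, as extended to two variables over finite fields in \citep{PS13,HL21,Vil23}.

\subsection{Other elimination algorithms}
In \citep{MeS16}, the solution set of a bivariate system over $\ZZ$ is computed by a Monte Carlo algorithm in almost optimal time. That output does not record multiplicities, so it does not determine the resultant. In \citep{MoS16}, the first few terms of a bivariate resultant are computed quickly. The cost is the degree times the number of terms, which is the classical bound when all of the terms are wanted.

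\subsection{Organization of this paper}
Section \ref{sec:alg} states the \ALG\ algorithm, proves that its output is correct, and bounds its probability of failure. Section \ref{sec:short} develops the arithmetic of short representatives. Section \ref{sec:cost} combines the two to prove the $\Ot(d^{1+\eps}L)$ bound and its versions for polynomial coefficients. Section \ref{sec:conc} lists some remaining questions.

\section{The \ALG\ algorithm}\label{sec:alg}
We count bit operations on a random access machine which can toss coins. We fix $0<\eps\leq1$. The notation $\Ot$ hides a power of $\ln(dL)$, and this power and all constants may depend on $\eps$. We freely use the quasi-linear algorithms in \citep{GG13} for multiplication, division, Newton inversion, Chinese remaindering, continued fractions, evaluation, interpolation, and gcds of integers or of polynomials over a finite field. For a vector or a matrix, $|\cdot|$ is the largest absolute value of an entry.

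Let $f=\sum f_iX^i$ and $g=\sum g_iX^i$ be nonzero, with $d=\deg f\geq\deg g$ and $d\geq2$. Let $R$ be the determinant of the $2d\times2d$ Sylvester matrix in which $g$ has formal degree $d$. Then $R=f_d^{d-\deg g}\Res(f,g)$, so it suffices to compute $R$. If $f_0=g_0=0$, then $R=0$. Otherwise, one of $f$, $f+g$, $f+2g$ has nonzero coefficients in degrees $0$ and $d$, and it can replace $f$ without changing $R$. Dividing $f$ by its content $c$ divides $R$ by $c^d$. We therefore assume that $f$ is primitive, that $f_0f_d\neq0$, and that all coefficients are less than $2^L$ in absolute value. By Hadamard's inequality, every minor of the Sylvester matrix is at most $2^n$ in absolute value, where
$$n=\lceil2dL+d\log_2(d+1)\rceil.$$

Until Section \ref{sec:zero}, we assume that $R\neq0$ and that we know a prime $\ell=\Ot(n)$ which does not divide $f_0f_dR$. Let $\beta$ be the least power of $\ell$ with $\beta\geq16d^34^L$, and let $\lambda=\log_2\beta$. Then $\lambda=O(L+\ln d)$ and $|R|\leq2^n\leq\beta^d$.

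\subsection{From the resultant to finite rings}\label{sec:rings}
Let $\cQ=\QQ[X]/(f)$, and let $V\subset\cQ$ be the lattice of integer polynomials of degree less than $d$, which we identify with $\ZZ^d$. For $h\in\cQ$, let $T_h$ be the matrix of multiplication by $h$. Let $\rho(h)$ be $1/f_d$ times the coefficient of $X^{d-1}$ in $hg^{-1}\bmod f$, and define the Hankel matrix
$$H_h=\bigl(\rho(X^{i+j}h)\bigr)_{0\leq i,j<d}.$$
Write $f_{[i]}=\sum_{j\geq i}f_jX^{j-i}$, and similarly for $g$. The \emph{B\'ezout matrix} $B$ is the $d\times d$ coefficient matrix of
\begin{equation}\label{eq:bezout}
\frac{f(X)g(Y)-f(Y)g(X)}{X-Y}=\sum_{i=0}^{d-1}X^i\cdot\bigl(gf_{[i+1]}-fg_{[i+1]}\bigr)(Y).
\end{equation}
It is symmetric, and $\det B=\pm R$; see \citep{BP94}. By (\ref{eq:bezout}), the product of $B$ and a vector takes four polynomial multiplications. Also, $|B|\leq2d4^L$, so
\begin{equation}\label{eq:beta}
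d^2|B|\leq\beta/8.
\end{equation}
The next lemma is classical.

\begin{lemma}\label{lem:hankel}
For $h,h'\in\cQ$, we have $BH_h=T_h$ and $H_hBH_{h'}=H_hT_{h'}=H_{hh'}$. In particular, $B^{-1}$ is the Hankel matrix $H=H_1$. Moreover, for $0\leq i\leq d$, the matrix $T_{f_{[i]}}$ has integer entries less than $2^L$ in absolute value.
\begin{proof}
For $0\leq k<d$,
$$X^kf_{[i]}\bmod f=\begin{cases}X^kf_{[i]}&k<i\\-X^{k-i}\sum_{j<i}f_jX^j&k\geq i.\end{cases}$$
This proves the last claim. It also shows that $\rho(gf_{[i+1]}X^k)$ is $1$ for $k=i$ and $0$ otherwise. Hence $\rho(gf_{[i+1]}v)$ is the coefficient of $X^i$ in $v\bmod f$, for every $v$. By (\ref{eq:bezout}), the $(i,k)$ entry of $BH_h$ is $\rho(gf_{[i+1]}X^kh)$, so $BH_h=T_h$. The identity $H_hT_{h'}=H_{hh'}$ follows from the linearity of $\rho$.
\end{proof}
\end{lemma}

Let $\cO$ be the ring of all $h\in\cQ$ for which $T_h$ is an integer matrix. Since $T_hB=BH_hB=BT_h^{\top}$, this ring acts on the finite group $C=V/BV$, which has $|R|$ elements.

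\begin{definition}
For $\theta\in\cO$, let $\Lambda(\theta)$ be the quotient of $C$ by the subgroup of elements which are annihilated by a power of $\theta$. We call $\theta$ \emph{admissible} if $X\theta$ is also in $\cO$.
\end{definition}

The element $\theta$ acts invertibly on $\Lambda(\theta)$. If $\theta$ is admissible, we let $X$ act on $\Lambda(\theta)$ as $(X\theta)\theta^{-1}$. For $v\in V$ of degree less than $d-1$, this action sends the class of $v$ to the class of $Xv$. Thus, the map $\ZZ[X]\to\Lambda(\theta)$ which applies a polynomial to the class of $1$ agrees with the natural projection on $V$. It is surjective, and we use it to regard $\Lambda(\theta)$ as a \emph{quotient ring} of $\ZZ[X]$. In this ring, the polynomials in $BV$ are zero and $\beta$ is a unit.

If $f$ is monic, then $\theta=1$ is admissible and $\Lambda(1)=C=\ZZ[X]/(f,g)$. In general, $f$ and $g$ may have a common root at infinity modulo some primes, and we need three rings. Let $f^*=X^df(1/X)$ and $g^*=X^dg(1/X)$. This reversed pair satisfies our assumptions with the same $\ell$, and we mark its objects with a star.

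\begin{lemma}\label{lem:three}
Let $c_0,\ldots,c_d$ be integers with $\sum c_if_i=1$, and let $\theta=\sum c_if_{[i]}$ and $\theta^*=\sum c_if^*_{[d-i]}$. Then $\theta$ and $\theta(1-\theta)$ are admissible for $(f,g)$, the element $\theta^*$ is admissible for $(f^*,g^*)$, and
$$|R|=\frac{\#\Lambda(\theta)\cdot\#\Lambda^*(\theta^*)}{\#\Lambda(\theta(1-\theta))}.$$
\begin{proof}
In $\cQ$, we have $f_{[0]}=0$ and $Xf_{[i+1]}=f_{[i]}-f_i$, so admissibility follows from Lemma \ref{lem:hankel}. By Fitting's lemma, $C=C_0\oplus C_1\oplus C_2$, where $\theta$ is nilpotent on $C_0$, the element $1-\theta$ is nilpotent on $C_1$, and both are invertible on $C_2$. Hence
$$\Lambda(\theta)\cong C_1\oplus C_2,\qquad\Lambda(1-\theta)\cong C_0\oplus C_2,\qquad\Lambda(\theta(1-\theta))\cong C_2.$$
It remains to show that $\Lambda^*(\theta^*)\cong\Lambda(1-\theta)$ as groups. By (\ref{eq:bezout}), $B^*$ is $-B$ with its rows and columns in reverse order. Therefore, $v\mapsto X^{d-1}v(1/X)$ induces an isomorphism from $C^*$ to $C$, which turns the action of $\theta^*$ into that of $\theta^*(1/X)$. In $\cQ$, we have $f^*_{[d-i]}(1/X)=\sum_{j\leq i}f_jX^{j-i}=f_i-f_{[i]}$, so $\theta^*(1/X)=1-\theta$.
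\end{proof}
\end{lemma}

A binary tree of extended gcds finds suitable $c_i$ with $O(L\ln d)$ bits. The three admissible elements are then obtained, as integer polynomials of degree at most $2d$, with $\Ot(d\lambda)$ operations. If $h$ is one of them, then the entries of $T_h$ and $T_{Xh}$ have $O(\lambda\ln d)$ bits.

From now on, $\Lambda$ is any one of the three rings, and our task is to find $\#\Lambda$. Let $\Lambda_{<i}$ be the subgroup generated by $1,X,\ldots,X^{i-1}$, and let $s_i$ be the order of the cyclic group $\Lambda_{<i+1}/\Lambda_{<i}$.

\begin{lemma}\label{lem:amort}
We have $\#\Lambda=s_0\cdots s_{d-1}$, $s_{i+1}\mid s_i$, and $s_i\leq\beta^{d/(i+1)}$.
\begin{proof}
The first claim holds because $\Lambda_{<d}=\Lambda$. Multiplying the relation $s_iX^i\in\Lambda_{<i}$ by $X$ gives the second. Finally, $s_i^{i+1}\leq s_0\cdots s_i\leq\#\Lambda\leq\beta^d$.
\end{proof}
\end{lemma}

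\subsection{Statement of the \ALG\ algorithm}\label{sec:statement}
We first extend $\ZZ$ to a ring with no small residue fields. Let $m=O(\ln n)$ be the least positive integer with $2^m>4mn$. For each prime $p\leq4mn$, find a monic irreducible polynomial of degree $m$ over $\FF_p$ by random search. Chinese remaindering combines these into a monic $\phi\in\ZZ[t]$ of degree $m$, at a total expected cost of $\Ot(n)$. Every residue field of
$$A=\ZZ[t]/(\phi)$$
at a maximal ideal has more than $4mn$ elements. Let $\Omega=\Lambda\otimes A$ and $\Omega_{<i}=\Lambda_{<i}\otimes A$. An element of $\Omega$ has $m$ \emph{coordinates} in $\Lambda$, with respect to $1,t,\ldots,t^{m-1}$. The quotient $\Omega_{<i+1}/\Omega_{<i}$ is generated by $X^i$ and is isomorphic to $A/s_iA$.

A \emph{character} of $\Lambda$ is an additive map $\chi:\Lambda\to\QQ/\ZZ$. It is \emph{faithful} if it vanishes on no nonzero ideal. We construct a faithful character in Lemma \ref{lem:chi}. Applied to each coordinate, it gives an $A$-linear map $\chi:\Omega\to(A\otimes\QQ)/A$, which also vanishes on no nonzero ideal.

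The following is one trial of the algorithm, for one ring $\Lambda$. The \emph{order} of an element is always its additive order.\\[.2cm]
\fbox{\parbox{4.7in}
{\begin{center}
Algorithm 2.1: The \ALG\ algorithm
\end{center}
\it
Choose $w\in\Omega$ at random, and define $\psi(v)=\chi(wv)$.\\
Let $M$ be the order of $\psi(1)$, and check that $M=0$ in $\Lambda$.\\
Let $h_{-1}=0$, $h_0=1$, $\gamma_{-1}=0$, $a_0'=0$, and $e=0$.\\[.15cm]
While $e<d$, perform the following stage:\\[.1cm]
\hspace*{10pt}For $i=e,\ldots,2e$, perform the following step:\\[.1cm]
\hspace*{20pt}\textnormal{($\text{S}_1$)} Let $\delta_i=\psi(X^ih_i)$ and $\gamma_i=\psi(X^{i+1}h_i)$.\\
\hspace*{42pt}Let $\sigma_i$ be the order of $\delta_i$.\\
\hspace*{42pt}Find $u_i\in A$, invertible modulo $M$, with $\delta_i=u_i/\sigma_i$.\\[.1cm]
\hspace*{20pt}\textnormal{($\text{S}_2$)} If $i>0$, check that $\sigma_i\mid\sigma_{i-1}$, and let\\
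\hspace*{42pt}$a_i'=(\sigma_{i-1}/\sigma_i)\,u_iu_{i-1}^{-1}\bmod M$.\\[.1cm]
\hspace*{20pt}\textnormal{($\text{S}_3$)} Find $a_i\in A$ with $a_i\delta_i=\gamma_i-a_i'\gamma_{i-1}$, and let\\
\hspace*{42pt}$h_{i+1}=(X-a_i)h_i-a_i'h_{i-1}$.\\[.1cm]
\hspace*{10pt}Check that $\sigma_{2e}h_{2e}=\sigma_{2e}h_{2e+1}=0$ in $\Omega$.\\
\hspace*{10pt}Replace $M$ by $\sigma_{2e}$, and then replace $e$ by $2e+1$.\\[.15cm]
Output $\sigma_0\sigma_1\cdots\sigma_{d-1}$.
}}\\

The trial \emph{fails}, and stops, if a check is not passed or if $u_i$ or $a_i$ does not exist. The checks make the output correct for every choice of $w$.

\begin{lemma}\label{lem:correct}
At the start of each stage, $M=s_{\max(e-1,0)}$, and $M$ annihilates $h_{e-1}$ and $h_e$ in $\Omega$. If the stage does not fail, then $\sigma_i=s_i$ for $e\leq i\leq2e$. Hence, a trial which does not fail outputs $\#\Lambda$.
\begin{proof}
The order of $\psi(1)$ divides $s_0$, so the initial check gives the first claim for $e=0$. Assume that it holds at the start of a stage. By the recurrence, $M$ annihilates every $h_i$ of the stage, so $\sigma_i\mid M$. Each $h_i\in A[X]$ is monic of degree $i$, and we claim that
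\begin{equation}\label{eq:orth}
\psi(X^jh_i)=0\qquad\text{for }0\leq j<i.
\end{equation}
Indeed, by induction on $i$, the value $\psi(X^jh_{i+1})$ is zero for $j\leq i-2$. For $j=i-1$ it is $\delta_i-a_i'\delta_{i-1}$, and for $j=i$ it is $\gamma_i-a_i\delta_i-a_i'\gamma_{i-1}$. These vanish by ($\text{S}_2$) and ($\text{S}_3$). Since $s_iX^i\in\Lambda_{<i}$, Equation (\ref{eq:orth}) gives $s_i\delta_i=0$, so $\sigma_i\mid s_i$.

For the converse, we show that $\sigma_ih_i=\sigma_ih_{i+1}=0$ in $\Omega$, by descending induction on $i$. For $i=2e$, this is the check at the end of the stage. If it holds for some $i>e$, then the recurrence gives $\sigma_ia_i'h_{i-1}=0$. Modulo $M$, the element $\sigma_ia_i'$ is $\sigma_{i-1}$ times a unit, so $\sigma_{i-1}h_{i-1}=0$. Also, $\sigma_{i-1}h_i=0$ because $\sigma_i\mid\sigma_{i-1}$. This completes the induction. Since $h_i$ is monic, we get $\sigma_iX^i\in\Omega_{<i}$, so $s_i\mid\sigma_i$. The first claim for the next stage now follows from the same check.
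\end{proof}
\end{lemma}

\subsection{Successful trials}
In this section, we give a sufficient condition for a trial to succeed, and we show that it holds with constant probability.

\begin{definition}
The map $\psi$ is \emph{regular} if, for every $j\geq1$, the only $v\in\Omega_{<j}$ with $\psi(v\,\Omega_{<j})=0$ is $v=0$.
\end{definition}

\begin{lemma}\label{lem:regular}
If $\psi$ is regular, then the trial does not fail.
\begin{proof}
Suppose that $h_i$ has been constructed. The element $s_ih_i$ lies in $\Omega_{<i}$, so (\ref{eq:orth}) and regularity give $s_ih_i=0$. Thus, $\delta_i=u/s_i$ for some $u\in A$. If $a\in A$ and $au\in s_iA$, then $\psi(ah_i\Omega_{<i+1})=0$. In that case $ah_i=0$, and hence $a\in s_iA$. So $u$ is not a zero divisor in the finite ring $A/s_iA$. It is therefore a unit there, and $\sigma_i=s_i$.

Write $M=M'M''$, where $M'=\gcd(M,\sigma_i^{\lceil\log_2M\rceil})$. The two factors are coprime, and $M'$ is a multiple of $\sigma_i$ with the same prime divisors. An element $u_i$ which is congruent to $u$ modulo $M'$ and to $1$ modulo $M''$ satisfies ($\text{S}_1$). The check in ($\text{S}_2$) holds by Lemma \ref{lem:amort}. In ($\text{S}_3$), both $\gamma_i$ and $a_i'\gamma_{i-1}$ are annihilated by $s_i$, and every element annihilated by $s_i$ is a multiple of $u_i/s_i$. The other checks follow from $s_ih_i=0$ and $s_{i+1}\mid s_i$.
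\end{proof}
\end{lemma}

\begin{lemma}\label{lem:prob}
If $w$ is uniformly distributed in $\Omega$, then $\psi$ is regular with probability at least $1/2$.
\begin{proof}
The ring $\Omega$ has at most $\log_2\#\Omega\leq mn$ maximal ideals, and each has index more than $4mn$. Therefore, $w$ fails to be a unit with probability at most $1/4$.

Suppose that $w$ is a unit, so that $\psi$ vanishes on no nonzero ideal, and suppose that regularity fails at $j$. The elements $v\in\Omega_{<j}$ with $\psi(v\,\Omega_{<j})=0$ form a nonzero finite $A$-module. Hence some nonzero $v$ among them is annihilated by a maximal ideal $\mathfrak m$ of $A$. Let $k=A/\mathfrak m$, let $p$ be its characteristic, and let $U_v$ be the $k$-span of $v,Xv,\ldots,X^{j-1}v$. Then $\psi(U_v)=0$. If these $j$ vectors were dependent, then $U_v$ would be a nonzero ideal. So $\dim_kU_v=j$.

We now count the possibilities. The elements of $A/s_iA$ which are annihilated by $\mathfrak m$ form a $k$-space of dimension $0$ if $p\nmid s_i$. If $p\mid s_i$, this dimension is $1$, because the elements annihilated by $p$ form a copy of $\FF_p[t]/(\phi)$. By the filtration of $\Omega$, two things follow. First, the elements of $\Omega_{<j}$ annihilated by $\mathfrak m$ form a space of dimension at most $j$, so there are fewer than $(\#k)^j/(\#k-1)$ choices for the line $kv$. Second, $j=\dim_kU_v$ is at most the number of $i$ with $p\mid s_i$. At most $m$ ideals $\mathfrak m$ lie over each $p$, so at most $m\sum_i\log_2s_i\leq mn$ pairs $(\mathfrak m,j)$ can occur.

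Finally, let $\pi:(A\otimes\QQ)/A\to\QQ/\ZZ$ take the coefficient of $t^{m-1}$. Every nonzero element has a multiple by a power of $t$ on which $\pi$ is nonzero. Hence $(w,v)\mapsto\pi(\chi(wv))$ is a perfect pairing on the finite group $\Omega$. For a fixed $v$ with $\dim_kU_v=j$, the probability that $\psi(U_v)=0$ is therefore at most $1/\#U_v=(\#k)^{-j}$. Each pair $(\mathfrak m,j)$ thus contributes a probability of at most $1/(\#k-1)\leq1/(4mn)$, and all of the pairs together contribute at most $1/4$.
\end{proof}
\end{lemma}

\section{Short representatives}\label{sec:short}
A stage of the \ALG\ algorithm works with polynomials of degree about $e$ whose coefficients have about $d/e$ digits in base $\beta$. Products of such polynomials from different stages are too long to compute. In this section, we replace all of them by polynomials of a common shape, and we show how to read exact values of $\chi$ from that shape.

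\subsection{Products of powers}
We begin with a version of the algorithm of \citet{KU11}. We need it over $\ZZ$, in both the direct and the transposed form. For a fixed number of variables, their argument is brief, and we include it.

\begin{lemma}\label{lem:KU}
Fix $\mu$. Let $b\geq2$ and $D,\tau\geq1$, and let $z_1,\ldots,z_\mu\in\ZZ[X]$ have degree at most $D$ and $1$-norm at most $2^\tau$. Let $\Phi$ be the matrix whose $b^\mu$ columns are the coefficient vectors of
$$z_1^{k_1}\cdots z_\mu^{k_\mu},\qquad0\leq k_1,\ldots,k_\mu<b.$$
If $\tau'\geq b\tau$, then the product of $\Phi$ or $\Phi^\top$ with a vector of $\tau'$-bit integers can be computed with $b^2(b^\mu+D)\tau'$ operations, up to logarithmic factors.
\begin{proof}
We may give $\Phi$ exactly $N=\mu bD$ rows. The entries of the product have $\Ot(\tau')$ bits, so it suffices to find them modulo each of the first $\Ot(\tau')$ primes $p>N$. Fix such a prime. For $0\leq x<N$, compute $\alpha_{xi}=z_i(x)\bmod p$, as an integer in $[0,p)$. Let $\Gamma$ be the integer matrix with entries $\alpha_{x1}^{k_1}\cdots\alpha_{x\mu}^{k_\mu}$. Modulo $p$, the map $\Phi$ is $\Gamma$ followed by interpolation at $0,\ldots,N-1$. Interpolation and its transpose cost $\Ot(N)$ operations \citep{BLS03}.

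It remains to multiply $\Gamma$ or $\Gamma^\top$ by a vector with entries in $[0,p)$, and we do this over $\ZZ$. The entries of the result have $O(b\ln p)$ bits, so they are determined by their residues modulo the primes $p'=O(b\ln p)$. Let $\Delta$ be the $p'\times b$ Vandermonde matrix of all points of $\FF_{p'}$. Modulo $p'$, each row of $\Gamma$ is a row of the tensor power $\Delta^{\otimes\mu}$, and the residues of the $\alpha_{xi}$ tell us which one. Thus $\Gamma\equiv\Sigma\,\Delta^{\otimes\mu}$, where $\Sigma$ has a single $1$ in each row and zeros elsewhere. Applying $\Sigma$ or its transpose costs $\Ot(N+b^\mu)$. Applying $\Delta^{\otimes\mu}$ or its transpose, one factor at a time, costs $\Ot(b^{\mu+1})$. There are $\Ot(b\tau')$ pairs $(p,p')$, which gives the bound.
\end{proof}
\end{lemma}

\subsection{High-order lifting for the B\'ezout matrix}
For Hankel matrices $E$ and $E'$, let $E*E'$ be the Hankel matrix whose first column is that of $EBE'$ and whose other $d-1$ defining entries are taken from the last column of $EBE'$. It is computed with a constant number of polynomial multiplications. We call a rational number \emph{$\ell$-integral} if its denominator is prime to $\ell$.

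\begin{definition}
A \emph{$k$-tail} is an $\ell$-integral Hankel matrix of the form $E=(H-Z)/\beta^k$, where $Z$ is an integer matrix with $|Z|\leq\beta^k$.
\end{definition}

\begin{lemma}\label{lem:tail}
For $k=O(d)$ and $1\leq P\leq(dL)^{O(1)}$, some $k$-tail can be computed modulo $\beta^P$ with $\Ot(dP\lambda)$ operations. A polynomial $r_k\in V$ with $|r_k|<\beta$ and $r_k=\beta^{-k}$ in $\Lambda$ can be computed with $\Ot(d\lambda)$ operations.
\begin{proof}
The matrix $H$ is a $0$-tail. Its entries are the coefficients of $X^{-1},\ldots,X^{1-2d}$ in the expansion of $(g^{-1}\bmod f)/f$ at infinity. Since $\ell\nmid f_dR$, they can be found modulo any power of $\ell$ in quasi-linear time, by a gcd modulo $\ell$ and Newton iteration.

The \emph{shift} of an $\ell$-integral Hankel matrix $E$ is $(E-W)/\beta$, where $W$ is an integer Hankel matrix with $W\equiv E\bmod\beta$ and $|W|\leq\beta/2$. If $E=(H-Z)/\beta^k$ for an integer matrix $Z$ with $|Z|\leq\beta^{k+1}/2$, then the shift of $E$ is a $(k+1)$-tail. In particular, this applies to a $k$-tail. For a $k$-tail $E$, we also have
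$$EBE=\frac{H-(2Z-ZBZ)}{\beta^{2k}},$$
and $|2Z-ZBZ|\leq\beta^{2k}(2+d^2|B|)\leq\beta^{2k+1}/2$ by (\ref{eq:beta}). Since $H$ is a Hankel matrix, $E*E$ has the same form, with the same bound. Its shift is therefore a $(2k+1)$-tail. The moves $k\mapsto k+1$ and $k\mapsto2k+1$ lead from $0$ to the desired index in $O(\ln d)$ moves. Each loses one digit in base $\beta$, so it suffices to start with $P+O(\ln d)$ digits of $H$.

For the second claim, let $r_k$ be the first column of $BE=(I-BZ)/\beta^k$. It is $\ell$-integral and its denominator is a power of $\ell$, so it lies in $V$. Its entries are at most $1+d|B|<\beta/2$, so it is determined by $E$ modulo $\beta$. Finally, $\beta^kr_k-1\in BV$.
\end{proof}
\end{lemma}

The tails also give the fractional parts of an integer multiple of $H$, and from these we build the character.

\begin{lemma}\label{lem:chi}
Let $N\geq2d$ and $P\geq1$ be at most $(dL)^{O(1)}$. There is a character $\chi$ of $\Lambda$ with the following properties.
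\begin{itemize}
\item[(a)] For every nonzero $v\in\Lambda$, some $\chi(X^iv)$ with $0\leq i<d$ has distance more than $1/\beta$ from $\ZZ$. In particular, $\chi$ is faithful.
\item[(b)] The values $\chi(X^j)$ for $0\leq j\leq N$ can be approximated modulo $1$, with error at most $\beta^{-P}$, using $\Ot(NP\lambda)$ operations.
\end{itemize}
\begin{proof}
Write $\Lambda=\Lambda(\theta)$, where $\theta$ now stands for any of the three admissible elements. Let $K=N+n$, and let $P'=P+c\lceil\ln K\rceil$ for a large enough constant $c$. Let $\kappa$ be an integer with $\kappa\beta^{d+P'}\equiv1\bmod R$. This integer is never computed. For $v\in V$, define
$$\chi(v)=\rho\bigl((\kappa\theta)^Kv\bigr)\bmod1.$$
Since $\rho(v)$ is the first entry of $Hv$, the map $\rho$ takes integer values on $BV$. Since $\#C\leq2^n$, an element of $C$ which is annihilated by a power of $\theta$ is annihilated by $\theta^n$. Hence $\chi$ is well defined on $\Lambda$. If $j\leq N$ and $v\in V$ represents $X^j$, then $\theta^jv-(X\theta)^j\in V$ is zero in $\Lambda$, so its product with $\theta^{K-j}$ lies in $BV$. Therefore,
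\begin{equation}\label{eq:chi}
\chi(X^j)=\rho\bigl((\kappa\theta)^KX^j\bigr)\bmod1\qquad\text{for }0\leq j\leq N.
\end{equation}

For (a), let $v\in V$ and $v'=(\kappa\theta)^Kv\in V$. By (\ref{eq:chi}), the values $\chi(X^iv)$ for $i<d$ are the entries of $Hv'$ modulo $1$. If $|Hv'-z|\leq1/\beta$ for an integer vector $z$, then $|v'-Bz|\leq d|B|/\beta<1$, so $v'=Bz$. As $\kappa\theta$ acts invertibly on $\Lambda$, it follows that $v=0$ in $\Lambda$.

For (b), call a Hankel matrix $S$ an \emph{$\eta$-sketch} of $h\in\cO$ if $|S|\leq1$ and $|S-H_h-Z|\leq\eta$ for some integer matrix $Z$. We first find a sketch of $\kappa$. By Cramer's rule, $|H|\leq\beta^d$, so a $d$-tail $E$ satisfies $|E|\leq2$. Lemma \ref{lem:tail} gives an integer Hankel matrix $W\equiv E\bmod\beta^{P'}$ with $|W|\leq\beta^{P'}/2$. The matrix
$$(E-W)/\beta^{P'}-\kappa H$$
is $\ell$-integral. Its product with $\beta^{d+P'}$ is an integer matrix, because $RH$ is one. Hence it is itself an integer matrix, and $-W/\beta^{P'}$ is a $2\beta^{-P'}$-sketch of $\kappa$.

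Next, let $h$ be $\theta$ or $X\theta$. The first and last columns of $T_h$ are integer vectors with entries of $O(\lambda\ln d)$ bits, and we find them by division by $f$ modulo a power of $\ell$. Since $H_\kappa T_h=H_{\kappa h}$, multiplying our sketch by these columns and reducing modulo $1$ gives a sketch of $\kappa h$. The error grows by a factor of $d|T_h|=\beta^{O(\ln d)}$.

Finally, sketches can be multiplied. For $h,h'\in\cO$ and integer matrices $Z,Z'$, Lemma \ref{lem:hankel} gives
$$(H_h+Z)B(H_{h'}+Z')=H_{hh'}+T_h^\top Z'+ZT_{h'}+ZBZ'\equiv H_{hh'}\pmod1.$$
If $S$ and $S'$ are the corresponding $\eta$-sketches and $\eta\leq1$, then $SBS'$ differs from the left side by at most $3d^2|B|\eta\leq3\beta\eta/8$. So $S*S'$, reduced modulo $1$ and rounded to $O(P'\lambda)$ bits, is a $\beta\eta$-sketch of $hh'$.

For each multiple $j$ of $d$ with $0\leq j\leq N$, repeated squaring now gives a sketch of $(\kappa X\theta)^j(\kappa\theta)^{K-j}$ with $O(\ln K)$ multiplications. Its error is at most $\beta^{-P}$ if $c$ is large enough. By (\ref{eq:chi}), the first columns of these sketches contain all of the desired values. There are $O(N/d)$ sketches, and each costs $\Ot(dP\lambda)$.
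\end{proof}
\end{lemma}

\subsection{Computing with short representatives}
Let $b=\lceil d^{\eps/5}\rceil$. We call an integer polynomial \emph{short} if its degree is $O(bd\ln d)$ and its coefficients have $O(b\lambda\ln d)$ bits. The constants can be fixed in advance, since the algorithm only multiplies together $O(\ln d)$ outputs of part (a) of the next lemma. We apply Lemma \ref{lem:chi} once, with sufficiently large $N=O(bd\ln d)$ and $P=O(b\ln d)$, at a cost of $\Ot(b^2d\lambda)$. The resulting character is the one used in Algorithm 2.1.

\begin{lemma}\label{lem:convert}
Let $e,K\geq1$ be integers with $eK=O(d)$. Each of the following tasks takes $\Ot(b^5d\lambda)$ operations.
\begin{itemize}
\item[(a)] Given $h\in\ZZ[X]$ of degree less than $e$ with coefficients in $[0,\beta^K)$, find a polynomial of degree $O(bd)$, with coefficients of $O(b\lambda)$ bits, which equals $\beta^{-K}h$ in $\Lambda$.
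\item[(b)] Given a short $v$ whose order in $\Lambda$ is at most $\beta^K$, find $\chi(X^jv)$ exactly for $0\leq j<e$.
\item[(c)] Given a short $v$, decide whether $v=0$ in $\Lambda$.
\end{itemize}
\begin{proof}
We apply Lemma \ref{lem:KU} to the polynomials $X^{b^i}$ with $b^i<e$, together with the polynomials $r_{b^i}$ of Lemma \ref{lem:tail} with $b^i\leq2K$. Their number $\mu$ satisfies $b^\mu\leq2b^2eK=O(b^2d)$, so $\mu$ is bounded. We may take $D=O(d)$ and $\tau=2\lambda$. The columns of $\Phi$ have degree $O(bd)$ and entries of $O(b\lambda)$ bits, and a product with $\tau'=\Ot(b\lambda)$ costs $\Ot(b^5d\lambda)$. For $0\leq j<e$ and $0\leq k\leq2K$, the digits of $j$ and $k$ in base $b$ select a column $\Phi_{jk}$, and
$$\Phi_{jk}=X^j\beta^{-k}\quad\text{in }\Lambda.$$

For (a), write $h=\sum_{j<e}\sum_{k=1}^Kc_{jk}X^j\beta^{K-k}$ with $0\leq c_{jk}<\beta$. The answer is $\sum c_{jk}\Phi_{jk}$, which is one product with $\Phi$.

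For (b), one polynomial multiplication turns the stored approximations of $\chi(X^i)$ into approximations of $\chi(X^iv)$ for all row indices $i$ of $\Phi$. We scale these binary fractions to integers and apply $\Phi^\top$. This gives approximations, modulo $1$, of all of the values $\chi(\Phi_{jk}v)$. The error is at most $\beta^{-P}\|v\|_1\|\Phi_{jk}\|_1$, which is less than $1/(8\beta)$ by the choice of $P$.

Fix $j$. Let $\tilde y_k\in[0,1)$ be the approximation of $\chi(X^j\beta^{-k}v)$, and let $y_k$ be the representative of the true value with $|y_k-\tilde y_k|<1/(8\beta)$. Then $z_k=\beta y_{k+1}-y_k$ is an integer, and we find it by rounding $\beta\tilde y_{k+1}-\tilde y_k$. The identity
$$y_{2K}=\beta^{-2K}\Bigl(y_0+\sum_{k=0}^{2K-1}z_k\beta^k\Bigr)$$
now gives $y_{2K}$ with error less than $\beta^{-2K}/8$. The denominator of $y_{2K}$ is at most $\beta^K$, so continued fractions recover it exactly. Then $\chi(X^jv)=\beta^{2K}y_{2K}\bmod1$. This costs $\Ot(K\lambda)$ for each $j$.

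For (c), approximate $\chi(X^iv)$ for $i<d$ as above, and apply Lemma \ref{lem:chi}(a).
\end{proof}
\end{lemma}

\section{Bit complexity of the \ALG\ algorithm for the benchmark problem}\label{sec:cost}
In this section, we prove the $\Ot(d^{1+\eps}L)$ bound. Since $b^5=O(d^\eps)$, it is enough to bound every part of the computation by $\Ot(b^5d\lambda)$. We first treat one trial, then the case $R=0$, and finally the choice of $\ell$.

\subsection{The cost of one trial}
We store an element of $\Omega$ as a list of $m$ short polynomials, one for each coordinate.

\begin{lemma}\label{lem:sample}
With $\Ot(b^5d\lambda)$ operations, we can produce an element $w\in\Omega$, in this form, whose distribution is within statistical distance $1/4$ of the uniform one.
\begin{proof}
We build the coordinates independently. For each power of two $e\leq d$, let $K$ be the least integer with $\beta^K\geq4md\,\beta^{d/e}$, so that $eK=O(d)$. For $e-1\leq j<2e-1$, draw an integer $x_j$ uniformly from $[0,\beta^K)$, and apply Lemma \ref{lem:convert}(a) to $\sum x_jX^j$. The coordinate is the sum of the results over all $e$. In $\Lambda$, it equals $\sum_j\beta^{-K_j}x_jX^j$, where $K_j$ is the value of $K$ used for $j$, and every $j<d$ occurs.

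By Lemma \ref{lem:amort}, $\beta^{K_j}\geq4md\,s_j$. So $x_j$ is within statistical distance $1/(4md)$ of an integer which is uniform modulo $s_j$. Replace $x_j$ by such an integer for each $j<d$. The term of index $j$ is then uniform in $\Lambda_{<j+1}/\Lambda_{<j}$. By induction and independence, the sum of the first $j$ terms is uniform in $\Lambda_{<j}$, and so the whole sum is uniform in $\Lambda$. We have made $md$ replacements in all.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:trial}
One trial of the \ALG\ algorithm can be carried out with $\Ot(b^5d\lambda)$ operations, whether or not it fails. It succeeds with probability at least $1/4$.
\begin{proof}
The probability follows from Lemmas \ref{lem:regular}, \ref{lem:prob}, and \ref{lem:sample}. We find $\psi(1)$ by applying Lemma \ref{lem:convert}(b), with $e=1$ and $K=d$, to the coordinates of $w$. To check whether an integer $\sigma\leq\beta^d$ annihilates a short polynomial, we apply Lemma \ref{lem:convert}(a) to the constant $\sigma$, multiply, and apply Lemma \ref{lem:convert}(c). The extra power of $\beta$ is a unit, so it does not affect the answer.

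There are $O(\ln d)$ stages. At the start of each, we hold $h_{e-1}$ and $h_e$ as lists of short polynomials. Let $K=\lceil d/\max(e,1)\rceil$. Lemmas \ref{lem:amort} and \ref{lem:correct} give the amortized bound
$$M\leq\beta^K,\qquad(3e+2)K=O(d).$$
The stage has three parts.

First, we compute $\psi(X^jh)$ for $h\in\{h_{e-1},h_e\}$ and $j<3e+2$. In terms of the coordinates $w^{(\nu)}$ and $h^{(\nu)}$,
$$\psi(X^jh)=\sum_{0\leq\nu,\nu'<m}t^{\nu+\nu'}\chi\bigl(X^jw^{(\nu)}h^{(\nu')}\bigr).$$
Each product $w^{(\nu)}h^{(\nu')}$ is annihilated by $M$, so $2m^2$ uses of Lemma \ref{lem:convert}(b) give all of the terms. The values lie in $M^{-1}A/A\cong A/MA$. After we reduce $\phi$ modulo $M$, an arithmetic operation in $A/MA$ costs $\Ot(K\lambda)$.

Second, we perform the $e+1$ steps. Once $\delta_i$ and $\gamma_i$ are known, step $i$ costs $\Ot(K\lambda)$. Indeed, $\sigma_i$ comes from gcds, and the candidate for $u_i$ is built as in the proof of Lemma \ref{lem:regular}. It is a unit modulo $M$ whenever a valid $u_i$ exists. We test and invert it with the determinant and the adjugate of an $m\times m$ matrix. The equation for $a_i$ is solvable exactly when its right side has the form $y/\sigma_i$ with $y\in A$, and then $a_i=yu_i^{-1}$.

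To obtain the $\delta_i$ and $\gamma_i$, we use the recursion of the fast Euclidean algorithm. The $k$ steps which begin at index $i$ send $(h_{i-1},h_i)$ to $(h_{i+k-1},h_{i+k})$ by a $2\times2$ \emph{transition matrix} over $(A/MA)[X]$ of degree at most $k$. We compute it from the \emph{window} of values $\psi(X^jh_{i-1})$ and $\psi(X^jh_i)$ with $i\leq j<i+2k$. If $k=1$, the window contains $\delta_i$ and $\gamma_i$, and the data of step $i-1$ are already known. If $k>1$, we recursively perform the first $k'=\lfloor k/2\rfloor$ steps. The window for the remaining steps has indices $i+k'\leq j<i+2k-k'$. Its entries at $j$ are combinations of the old entries at $j,\ldots,j+k'$, with coefficients from the first transition matrix. So the new window takes a constant number of polynomial multiplications. We then recursively perform the remaining steps and multiply the two matrices. For $i=e$ and $k=e+1$, the total cost is $\Ot((e+1)K\lambda)=\Ot(d\lambda)$.

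Third, we update the stored polynomials. In coordinates, the transition matrix of the stage is a $2m\times2m$ matrix over $(\ZZ/M\ZZ)[X]$ of degree at most $e+1$. For each entry $y$, we apply Lemma \ref{lem:convert}(a) to $\beta^Ky\bmod M$. The result equals $y$ modulo $M\Lambda$. Since $M$ annihilates $h_{e-1}$ and $h_e$, multiplying their coordinates by the new matrix, over $\ZZ[X]$, gives representatives of $h_{2e}$ and $h_{2e+1}$. This adds $O(bd)$ to the degrees and $O(b\lambda)$ to the lengths of the coefficients, so the representatives remain short through all of the stages.

In total, the trial uses Lemma \ref{lem:convert} and the multiplication of short polynomials $O(m^2\ln d)$ times.
\end{proof}
\end{lemma}

\subsection{Vanishing resultants}\label{sec:zero}
We now drop the assumption that $R\neq0$. A Las Vegas algorithm must certify the answer $0$. The usual certificate is the gcd over $\ZZ$, but the standard bound on its size is quadratic in $d$. Instead, we lift a modular gcd to a precision which is inversely proportional to its degree.

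\begin{lemma}\label{lem:zero}
Let $\ell=\Ot(n)$ be a prime with $\ell>2d$ and $\ell\nmid f_d$, and suppose that the gcd of $f$ and $g$ modulo $\ell$ has degree $k\geq1$. There is a test, using $\Ot(b^5d\lambda)$ operations, which accepts only if $R=0$. If the gcd over $\QQ$ also has degree $k$, then it accepts with probability at least $1/2$.
\begin{proof}
Let $G_0$ be the monic gcd modulo $\ell$, and let $K=\lfloor d/k\rfloor+1$. Draw $c$ uniformly from $[0,\ell)$, and let $F=f+cg$. We reject unless $G_0$ and $F/G_0$ are coprime modulo $\ell$. If they are, Hensel's lemma lifts $G_0$ to a unique monic factor $G$ of $F$ modulo $\beta^K$. We accept if $G$ divides both $f$ and $g$ modulo $\beta^K$.

If the test accepts, then the cokernel of the Sylvester matrix maps onto the ring $(\ZZ/\beta^K\ZZ)[X]/(G)$. This ring has $\beta^{kK}>\beta^d\geq|R|$ elements, so $R=0$. Conversely, suppose that the monic gcd over $\QQ$ has degree $k$. It is $\ell$-integral, it reduces to $G_0$, and its two cofactors are coprime modulo $\ell$. Each root of $G_0$ therefore excludes at most one value of $c$. For all other $c$, the lift $G$ is the true gcd modulo $\beta^K$, and the test accepts.

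We lift by Newton iteration. If $G$ divides $F$ modulo $\ell^a$ and $F\equiv y+y'G\bmod G^2$, with $y,y'$ of degree less than $k$, then $G+(y/y'\bmod G)$ divides $F$ modulo $\ell^{2a}$. Since $kK\leq2d$, arithmetic modulo $(G^2,\beta^K)$ costs $\Ot(d\lambda)$. It remains to reduce $F$, $f$, or $g$ modulo $(G^2,\beta^K)$, which is needed $O(\ln(dL))$ times.

For the $\mu=O(1)$ indices $i$ with $b^i\leq d$, compute $X^{b^i}\bmod(G^2,\beta^K)$ by repeated squaring. Write it as $z_i(X,\beta)$, where $z_i(X,Y)$ has degree less than $2k$ in $X$, degree less than $K$ in $Y$, and coefficients in $[0,\beta)$. In the polynomial to be reduced, replace $X^j$ by $\prod_iz_i^{j_i}$, where the $j_i$ are the digits of $j$ in base $b$. After the reversible substitution $Y=X^{2k\mu b}$, expanding the resulting sum is an instance of Lemma \ref{lem:KU} with $b^\mu\leq bd$, $D=O(bd)$, and $\tau'=O(b\lambda)$. We then undo the substitution, set $Y=\beta$, and divide by $G^2$ modulo $\beta^K$. The dividend now has degree $O(bk)$, so this is within the bound.
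\end{proof}
\end{lemma}

\subsection{Finishing the bound on the \ALG\ algorithm}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a Las Vegas algorithm which, given $f,g\in\ZZ[X]$ of degree at most $d$ with coefficients of at most $L$ bits, computes $\Res(f,g)$ with an expected number of $\Ot(d^{1+\eps}L)$ bit operations. The same bound holds for $\disc(f)$.
\begin{proof}
Normalize the input as at the start of Section \ref{sec:alg}. Draw $\ell$ uniformly from the first $4n$ primes greater than $2d$. If $\ell\mid f_0f_d$, draw again. Otherwise, compute the gcd of $f$ and $g$ modulo $\ell$.

If the gcd is not constant, run the test of Lemma \ref{lem:zero}. Output $0$ if it accepts, and draw a new $\ell$ if it rejects.

If the gcd is constant, then $\ell\nmid R$. For each of the three rings of Lemma \ref{lem:three}, construct $\chi$ and repeat Algorithm 2.1 until a trial succeeds. By Lemmas \ref{lem:correct} and \ref{lem:trial}, this gives $|R|$ at an expected cost of $\Ot(b^5d\lambda)$. Since $\ell$ is odd, the sign of $R$ is determined by $R\bmod\ell$, which the fast Euclidean algorithm provides.

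It remains to count the draws. Over any field in which $f_d\neq0$, the degree of the gcd is the corank of the Sylvester matrix. Fix a nonzero minor of this matrix of the largest possible order. Its product with $f_0f_d$ has at most $2n$ prime divisors. So, with probability at least $1/2$, we have $\ell\nmid f_0f_d$ and the gcds over $\FF_\ell$ and $\QQ$ have the same degree. Each draw therefore leads to an answer with probability at least $1/4$. The claim for the discriminant follows by taking $g=f'$.
\end{proof}
\end{theorem}

If $f$ is monic and irreducible, then $\Res(f,g)$ is the norm of $g$ in the number field $\QQ[X]/(f)$. Thus, norms can be computed in almost linear time without any assumption on the Galois group. In addition, a successful trial shows that $\Omega\cong\bigoplus_iA/s_iA$, so the $s_i$ are the invariant factors of $\Lambda$. For monic $f$ and $R\neq0$, the algorithm therefore determines the group $\ZZ[X]/(f,g)$, and $s_0$ generates the ideal $(f,g)\cap\ZZ$.

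\subsection{Polynomial coefficients}
Because Theorem \ref{thm:main} holds for every input, we may apply it to the very special inputs which Kronecker substitution produces.

\begin{theorem}\label{thm:multi}
Fix $\eps>0$ and $k\geq1$. Let $f,g\in\ZZ[X,Y_1,\ldots,Y_k]$ have degree at most $d$ in each variable and coefficients of at most $L$ bits. Then $\Res_X(f,g)$ can be computed by a Las Vegas algorithm with an expected number of $\Ot(d^{2k+1+\eps}L)$ bit operations.
\begin{proof}
The resultant has degree at most $2d^2$ in each $Y_i$, and its coefficients are less than $2^{\tau-1}$ in absolute value for some $\tau=\Theta(d(L+\ln d))$. The substitution $Y_i=2^{\tau(2d^2+1)^{i-1}}$ is injective on such polynomials and can be reversed in quasi-linear time. In particular, it preserves the degrees of $f$ and $g$ in $X$, so it commutes with the resultant. It turns $f$ and $g$ into polynomials in $\ZZ[X]$ with coefficients of $\Ot(d^{2k}L)$ bits, and Theorem \ref{thm:main} applies.
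\end{proof}
\end{theorem}

The dense size bound for this resultant is $\Ot(d^{2k+1}L)$, and the modular algorithm takes $\Ot(d^{2k+2}L)$ operations. The case $k=1$ is the projection step for plane curves. Finally, we settle the case which was left open in \citep{Vil23}.

\begin{theorem}\label{thm:finite}
Fix $\eps>0$. Let $f,g\in\FF_q[X,Y]$ have degree at most $d$ in $X$ and at most $L\geq1$ in $Y$. Then $\Res_X(f,g)$ can be computed by a Las Vegas algorithm with an expected number of $O((dL)^{1+\eps})\cdot(\ln q)^{1+o(1)}$ bit operations.
\begin{proof}
If $q$ is small, pass to an extension of degree $O(\ln(dL))$, so that the field $\FF$ has at least $c(dL)^2$ elements for a large constant $c$. We repeat the proof of Theorem \ref{thm:main} with $\FF[Y]$, $\FF(Y)$, and $\FF((1/Y))$ in place of $\ZZ$, $\QQ$, and $\mathbb R$, and with $|a|=2^{\deg a}$. The order of an element becomes its monic annihilator, and the order of a module becomes the characteristic polynomial of $Y$. The nearest integer becomes the polynomial part, and rounding to a given precision becomes truncation. The following changes are needed.

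In the normalization, we use three distinct constants in place of $0,1,2$. We take $n=2dL$, which bounds the degree of every minor and the dimension of $C$. We take $\ell=Y-y_0$ for a random $y_0\in\FF$, and $\beta=\ell^{2L+3}$. The absolute value is ultrametric, so the factors $d$ and $d^2$ disappear from the estimates of Section \ref{sec:short}, and $|B|\leq|\beta|/8$ replaces (\ref{eq:beta}). The algorithm gives $R$ up to a constant factor, which is determined by $R(y_0)$.

Every residue field of $\FF[Y]$ already has more than $4n$ elements, so we take $A=\FF[Y]$ and $m=1$. In Lemma \ref{lem:prob}, we count maximal ideals and prime divisors by dimensions and degrees, which are at most $n$ in total. For $\pi$, we take the coefficient of $Y^{-1}$, which gives a perfect $\FF$-bilinear pairing. In Lemma \ref{lem:sample}, we take $K=\lceil d/e\rceil$, and the resulting $w$ is exactly uniform.

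In Lemma \ref{lem:KU}, we evaluate $Y$ at points of $\FF$ instead of reducing modulo primes $p$, and we evaluate $X$ at $N$ distinct points of $\FF$. For the products with $\Gamma$ and $\Gamma^\top$, we use the following result of \citet[Sections 4 and 7]{KU11}. For fixed $\mu$ and $\eta>0$, the evaluation at $b^\mu$ points of a polynomial over $\FF$ in $\mu$ variables, of degree less than $b$ in each, takes $O(b^{\mu(1+\eta)})\cdot(\ln\#\FF)^{1+o(1)}$ bit operations, and so does the transposed map. We apply this to the rows of $\Gamma$ in groups of $b^\mu$.

All other work consists of $\Ot(b^5dL)$ operations in $\FF$. Taking $\eta$ small and decreasing $\eps$ gives the stated bound.
\end{proof}
\end{theorem}

\section{Conclusion}\label{sec:conc}
We have shown that the resultant and the discriminant of integer polynomials can be computed in time almost linear in the size of the input. In the analysis of subdivision algorithms, a bound on the discriminant limits how many roots can be close together. In the \ALG\ algorithm, a bound on the resultant limits how many invariant factors can be large, and this pays for computing the resultant itself.

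The result is asymptotic. The logarithmic factors in Lemma \ref{lem:KU} have an exponent of order $1/\eps$, and we do not claim that the algorithm is faster than the modular method at the degrees which occur in practice.

Several questions remain:
\begin{itemize}
\item Randomness is used to choose $\ell$, $\phi$, and $w$, and to certify a vanishing resultant. Is there a deterministic algorithm with the same complexity?
\item The factor $d^\eps$ comes only from the conversions based on Lemma \ref{lem:KU}. Can these be done in quasi-linear time, so that the resultant costs $\Ot(dL)$?
\item A single principal subresultant coefficient also has $\Ot(dL)$ bits, as does the determinant of a $d\times d$ Toeplitz matrix with $L$-bit entries. Our proof uses the ring structure of $\Lambda$, and we do not know a substitute for it in these cases.
\item The resultant of $k+1$ polynomials in $k$ variables is the natural next case. There, the polynomials may have a common curve modulo a prime, so counting the elements of a finite ring is no longer enough.
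\end{itemize}

\end{document}
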